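\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}

\def\CC{\mathbf{C}}
\def\RR{\mathbf{R}}
\def\QQ{\mathbf{Q}}
\def\ZZ{\mathbf{Z}}
\def\HH{\mathbf{H}}
\def\BB{\mathbf{B}}
\def\Qb{\overline{\mathbf{Q}}}
\def\fk{\mathfrak{k}}
\def\fp{\mathfrak{p}}
\def\fm{\mathfrak{m}}
\def\cO{\mathcal{O}}
\def\cF{\mathcal{F}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
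\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{obs}[theorem]{Remark}
\numberwithin{equation}{section}

\title[André--Oort with derivatives]{André--Oort with derivatives\\ for Shimura varieties of abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G18, 14G35, 11G15, 11J81, 03C64}
\keywords{André--Oort conjecture; derivatives of modular functions; periods; complex multiplication; o-minimality}

\begin{document}

\begin{abstract}
We prove that, on a Shimura variety of abelian type, the CM points at which a non-zero differential polynomial in modular functions vanishes lie in finitely many proper special subvarieties. The coefficients may be arbitrary complex numbers. For products of modular curves and algebraic coefficients, this is Pila's conjecture ``André--Oort with derivatives''.

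The result follows from a structure theorem, uniform in families, for CM points on subvarieties of the moduli space of abelian varieties with a frame of their de Rham cohomology. These points are transcendental, and we count their conjugates under automorphisms of $\CC$. To control the conjugates we use OpenAI's recent theorem on the periods of CM abelian varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

The André--Oort conjecture implies that the CM points at which a non-zero modular function vanishes lie in finitely many proper special subvarieties. It was proved by Pila \cite{pila11} in 2011 for products of modular curves, by Tsimerman \cite{tsimerman} for Siegel modular varieties, and by Pila, Shankar and Tsimerman \cite{PST} in general.

It is natural to ask the same question for the \emph{derivatives} of modular functions. Let $j$ be the elliptic modular function on the upper half-plane $\HH$, and define $J:\HH^n\to\CC^{3n}$ by
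$$
J(\tau_1,\dots,\tau_n)=\big(j(\tau_i),j'(\tau_i),j''(\tau_i)\big)_{1\le i\le n}.
$$
Pila proposed the following statement, which we formulate for points (see \cite{spence19}, Section 1).

\begin{conj}[Pila]\label{conj-pila}
Let $V\subsetneq\CC^{3n}$ be a closed subvariety defined over $\Qb$. The CM points $\tau\in\HH^n$ with $J(\tau)\in V$ lie in finitely many $\SL_2(\ZZ)^n$-orbits of proper special subvarieties of $\HH^n$.
\end{conj}

Two difficulties appear. The map $J$ is not invariant under $\SL_2(\ZZ)^n$, so that each CM point of $Y(1)^n$ has infinitely many chances to meet $V$. Moreover, $J(\tau)$ involves periods and is in general transcendental, whereas the proofs of André--Oort rest on Galois conjugation. Spence \cite{spence19} proved Conjecture \ref{conj-pila} assuming the algebraic independence of the non-zero values of $j'$ at CM points with distinct CM fields. In higher dimension, functional transcendence theorems for derivatives are known \cite{MPT,BCFN,BT}, but to our knowledge no André--Oort statement has been proved for them.

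\subsection{Derivatives of modular functions at CM points}\label{intro-der}

Let $S$ be a connected Shimura variety of abelian type, uniformized by a Hermitian symmetric domain $D$ with compact dual $\check D$. Choose a point $o'\in\check D$ and a parabolic subgroup of the complex group opposite to the stabilizer of $o'$. Its unipotent radical $N^+$ is commutative, and $z\mapsto\exp(z)o'$ identifies $\Lie N^+\cong\CC^n$ with a Zariski open subset of $\check D$. We assume that this subset contains $D$. The usual coordinates on the Siegel upper half-space, on $\HH^n$, and on the bounded realization of $D$ are all of this form.

Let $\mathcal K$ be the field of meromorphic functions on $D$ generated over $\CC$ by the rational functions on $S$ and by their partial derivatives of all orders with respect to $z$.

\begin{theorem}[see Paragraph \ref{proof-der}]\label{thm-der}
Let $\Phi\in\mathcal K$ be non-constant, let $L\subset\CC$ be a finitely generated field, and let $d\ge1$. Consider the CM points $x\in D$ at which $\Phi$ either is not holomorphic or satisfies
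$$
[L(\Phi(x)):L]\le d.
$$
Their images lie in a finite union of proper special subvarieties of $S$.
\end{theorem}

This applies in particular to the zeros of $\Phi$.

\begin{coro}\label{coro-pila}
Conjecture \ref{conj-pila} holds for every closed subvariety $V\subsetneq\CC^{3n}$, whether or not it is defined over $\Qb$.
\end{coro}

\subsection{CM points in the moduli space of frames}\label{intro-frames}

Theorem \ref{thm-der} comes from a more precise geometric statement. Let $\HH_g$ be the Siegel upper half-space, $A_g$ the coarse moduli space of principally polarized abelian varieties of dimension $g$, and $j_g:\HH_g\to A_g$ the uniformization map. Let $B_g$ be the moduli space of such abelian varieties endowed with a symplectic basis of $H^1_{\rm dR}$ adapted to the Hodge filtration. By \cite{fonseca}, it is a smooth quasi-affine variety over $\QQ$, and period matrices give a uniformization
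$$
u:\BB=\{s\in\Sp_{2g}(\CC)\mid so\in\HH_g\}\longrightarrow\Sp_{2g}(\ZZ)\backslash\BB=B_g(\CC).
$$
Here $o$ is the standard base point of the Lagrangian Grassmannian.

A \emph{special subdomain} $D\subset\HH_g$ is an analytic component of the inverse image of a special subvariety of $A_g$. It is homogeneous under a semisimple $\QQ$-subgroup $H_D\subset\Sp_{2g}$, its connected algebraic monodromy group. For $s\in\BB$ with $so\in D$, we put
$$
\cO(D,s)=H_D(\CC)s\cap\BB .
$$
The image $u(\cO(D,s))$ is a closed irreducible subvariety of $B_g$, of dimension $\dim H_D$, lying over $j_g(D)$. These images play the role of special subvarieties of $B_g$.

\begin{theorem}[see Section \ref{sec-proof}]\label{thm-main}
Let $V\subset B_{g}\times\mathbf A^n$ be a closed complex subvariety, with fibers $V_w\subset B_g$. Let $L\subset\CC$ be a finitely generated field, and let $d\ge1$. There is a finite set $\Sigma$ of special subvarieties of $A_g$ with the following property.

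Let $(s,w)\in\BB\times\CC^n$ be such that $so$ is a CM point, $[L(s,w):L]\le d$, and $u(s)\in V_w$. Then there is a special subdomain $D\ni so$ such that
$$
j_g(D)\in\Sigma\qquad\text{and}\qquad u(\cO(D,s))\subset V_w .
$$
\end{theorem}

The degree condition concerns the period matrix $s$, and not the point $u(s)$. It holds automatically for $s=\left(\begin{smallmatrix}1&\tau\\0&1\end{smallmatrix}\right)$ with $\tau$ a CM point, and it cannot be omitted (Example \ref{ex-degree}). When $V$ is the inverse image of a subvariety of $A_g$, one recovers the André--Oort conjecture for $A_g$.

Here is a second application. Let $C_g$ be the coarse moduli space of principally polarized abelian varieties with a Lagrangian complement to the Hodge filtration in $H^1_{\rm dR}$. The Hodge decomposition defines a real analytic section $c:A_g\to C_g$.

\begin{theorem}[see Paragraph \ref{proof-split}]\label{thm-split}
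Let $\mathcal S\subset A_g$ be any set of CM points. Every irreducible component of the Zariski closure of $c(\mathcal S)$ is the Zariski closure of $c(Y)$ for some special subvariety $Y\subset A_g$.
\end{theorem}

This extends Spence's André--Oort theorem for almost holomorphic modular functions on products of modular curves \cite{spence18}.

\subsection{Interlude: periods of CM abelian varieties}

Our proofs use one recent result from transcendental number theory, namely the CM case of Grothendieck's period conjecture. Let $A$ be an abelian variety over $\Qb$. A \emph{period matrix} of $A$ is a matrix whose columns are the coordinates of a basis of $H^1_{\rm dR}(A/\Qb)$ in a basis of $H^1(A(\CC),\ZZ)$.

\begin{theorem}[OpenAI \cite{openai}, 2026]\label{thm-gpc}
If $A$ is a CM abelian variety over $\Qb$, not necessarily simple, with period matrix $P$, then
$$
\trdeg_{\Qb}\Qb(P)=\dim\MT(A).
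$$
\end{theorem}

At the time of writing, \cite{openai} is a preprint accompanied by a Lean formalization. We rely on the account of its results in \cite{xiang}, Sections 3.1 and 4.2, where the CM case is expressed in terms of eigenperiods. We take Theorem \ref{thm-gpc} as given, and use it only in Lemma \ref{lemma-A0}.

Let us explain its role. Suppose that $so$ is a CM point with Mumford--Tate torus $T$, and that $\sigma\in\Aut(\CC)$ fixes $s$, $2\pi i$, and the reflex field. The theory of complex multiplication gives
$$
\sigma(u(s))=u(hts),\qquad h\in\GSp_{2g}(\QQ),\quad t\in T(\CC).
$$
The matrix $h$ can be taken of small height, but $t$ is transcendental in general. Theorem \ref{thm-gpc} allows us to modify $\sigma$, without changing its action on the algebraic closure of $L$, so that the eigenvalues of $t$ become algebraic of small height. One cannot simply arrange that $t=1$, because the equations of $V$ may themselves involve periods.

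We then count the pairs $(h,t)$. This produces homogeneous subvarieties of $V_w$ through the conjugates of $u(s)$, and we carry them back to $u(s)$ by means of the Gauss--Manin connection.

\subsection{Scholia}

\subsubsection{} The closest earlier work is Spence's \cite{spence19}. The idea of using algebraic independence of periods to restore Galois conjugation, and of leaving the non-invariant data as parameters of a definable family, is his. For $V$ defined over $\Qb$, Corollary \ref{coro-pila} also follows by combining his theorem with Theorem \ref{thm-gpc}, and he gives more precise and uniform conditional versions in that setting. His argument uses explicit formulas for $j'$ and $j''$. What is new here is the passage to all Shimura varieties of abelian type, the treatment of transcendental coefficients, and the description by the orbits $\cO(D,s)$.

\subsubsection{} The general plan is that of Pila and Zannier \cite{PZ}. Counting matrices of isogenies goes back to Habegger and Pila \cite{HP}, and Proposition \ref{prop-finite} adapts an argument of Ullmo \cite{ullmo}. Proposition \ref{prop-AL} is a consequence of the Ax--Schanuel theorem for period torsors \cite{BCFN,BT}; for the function $j$, results of this kind are due to Pila \cite{pila13}. Lemma \ref{lemma-recip} is a matrix form of the reciprocity law behind canonical models of automorphic bundles (cf. \cite{milne90}, Chapter III).

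\section*{Terminology and conventions}

Varieties are complex unless otherwise stated, and are identified with their sets of complex points. For a subfield $L\subset\CC$, we denote by $\overline L$ its algebraic closure in $\CC$. The \emph{locus} of a point over $\overline L$ is the smallest closed subvariety defined over $\overline L$ which contains it. If $L$ is countable, the locus is the Zariski closure of the orbit under $\Aut(\CC/\overline L)$, and two points with the same locus are conjugate under this group. The \emph{height} of a tuple of algebraic numbers is the maximum of the absolute multiplicative heights of its entries. \emph{Definable} means definable with parameters in the o-minimal structure $\RR_{\rm an,exp}$.

We put $G=\Sp_{2g}$, $\Gamma=G(\ZZ)$ and $\mathfrak g=\Lie G(\CC)$. We embed $\HH_g$ in the Lagrangian Grassmannian of $\CC^{2g}$ by sending $\tau$ to the span of the columns of $\binom{\tau}{1}$. The point $o$ is the span of the last $g$ basis vectors, and $\fp\subset\mathfrak g$ is the Lie algebra of its stabilizer. We denote by $\cF\subset\HH_g$ Siegel's fundamental domain, and by $\BB_\cF$ the set of $s\in\BB$ with $so\in\cF$. The zero Lie algebra counts as semisimple.

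\part{The geometry of the moduli space of frames}

\section{Uniformization and invariant vector fields}

In this section we fix the uniformization of $B_g$, and show that containing the leaf of an invariant foliation is an algebraic condition.

\subsection{Uniformization}\label{unif}

A point of $B_g$ is a triple $(A,\lambda,(\omega_1,\dots,\omega_g,\eta_1,\dots,\eta_g))$. Here $(A,\lambda)$ is a principally polarized abelian variety, and the $\omega_i,\eta_i$ form a symplectic basis of $H^1_{\rm dR}(A)$ with $\omega_i\in F^1$. We attach to it the basis
$$
e=\Big(\eta_1,\dots,\eta_g,\frac{\omega_1}{2\pi i},\dots,\frac{\omega_g}{2\pi i}\Big).
$$
A \emph{marking} is an identification $H^1(A,\ZZ)\cong\ZZ^{2g}$ given by integration over $\delta_1,\dots,\delta_g,\gamma_1,\dots,\gamma_g$, where $(\gamma,\delta)$ is a symplectic basis of $H_1(A,\ZZ)$. Given a marking, the coordinates of $e$ are the columns of a matrix $s\in\BB$, and $so$ is the Hodge filtration. This induces a biholomorphism $\Gamma\backslash\BB\cong B_g$ \cite{fonseca}, and $u:\BB\to B_g$ is the resulting covering map.

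\begin{lemma}\label{lemma-def}
The restriction of $u$ to $\BB_\cF$ is definable.
\end{lemma}

\begin{proof}
The uniformization of the moduli space of level $3$ is definable on an open Siegel set containing $\cF$ \cite{PS}. By \cite{BM}, Theorem 1.2 (see \cite{BT}, Corollary 2.3), the flat sections given by the marking are definable maps from this set to the total space of the de Rham bundle. The point $u(s)$ is obtained by taking linear combinations of these sections with coefficients given by $s$, and then forgetting the level structure.
\end{proof}

\subsection{Leaves}

Write the Gauss--Manin connection over $B_g$ as $\nabla e=e\,\vartheta$. Then $\vartheta$ is a matrix of algebraic $1$-forms defined over $\QQ(2\pi i)$. Since a marking is flat, we have $u^*\vartheta=s^{-1}ds$. Hence every $\xi\in\mathfrak g$ defines an algebraic vector field $v_\xi$ on $B_g$ by $\vartheta(v_\xi)=\xi$, and $v_\xi$ lifts to the left invariant vector field $\xi$ on $\BB$. The higher Ramanujan vector fields of \cite{fonseca} are among the $v_\xi$.

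\begin{defi}
For $b=u(s)$ and a Lie subalgebra $\fk\subset\mathfrak g$, we denote by $\Lambda(b,\fk)$ the Zariski closure in $B_g$ of the germ $u(s\exp\fk)$ at $b$.
\end{defi}

\begin{lemma}\label{lemma-leaf}
\begin{enumerate}
\item If $\sigma\in\Aut(\CC)$ fixes $2\pi i$, then $\sigma\Lambda(b,\fk)=\Lambda(\sigma b,\sigma\fk)$.
\item If $V\subset B_g\times\mathbf A^n$ is closed, the condition $\Lambda(b,\fk)\subset V_w$ is Zariski closed in $(b,w,\fk)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Taylor's formula, a function $F$ regular at $b$ vanishes on the germ $u(s\exp\fk)$ if and only if $(v_{\xi_1}\cdots v_{\xi_r}F)(b)=0$ for all $r\ge0$ and all $\xi_1,\dots,\xi_r\in\fk$. This gives (1), because $\sigma(v_\xi)=v_{\sigma\xi}$. For (2), apply it to local equations of $V$, choosing a basis of $\fk$ which depends regularly on $\fk$ locally on the Grassmannian.
\end{proof}

\section{Homogeneous subvarieties and the Ax--Lindemann property}

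In this section we show that an algebraic family of period matrices inside $u^{-1}(V)$ forces $V$ to contain orbits of a monodromy group.

\subsection{Recollections on weakly special subdomains}\label{ws}

A special subdomain of $\HH_g$ is a set $X=\mathbf M(\RR)^+x$, where $\mathbf M$ is the Mumford--Tate group of a point $x$. A decomposition $\mathbf M^{\rm ad}=\mathbf M_1\times\mathbf M_2$ over $\QQ$ gives a decomposition $X=X_1\times X_2$. The sets $D=X_1\times\{y\}$ are the \emph{weakly special subdomains}, and $H_D$ is the connected normal subgroup of $\mathbf M^{\rm der}$ lying over $\mathbf M_1$. Points are weakly special. We use the following standard facts (see \cite{moonen,UY}).

\begin{itemize}
\item[(W1)] For $x\in D$, the set $D=H_D(\RR)^+x$ is totally geodesic. The orbit $\check D=H_D(\CC)x$ is a flag variety, and $D=\check D\cap\HH_g$. If $\Gamma'$ has finite index in $\Gamma\cap H_D(\RR)^+$, then $\Gamma'$ is Zariski dense in $H_D$, and $\Gamma'\backslash D\to A_g$ is a finite morphism of algebraic varieties.
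\item[(W2)] A non-empty intersection of weakly special subdomains is weakly special. A weakly special subdomain is special if and only if it contains a CM point.
\item[(W3)] Identify $T_x\HH_g$ with the $(-1)$-eigenspace $\mathfrak t_x\subset\Lie G(\RR)$ of the Cartan involution at $x$. The subalgebra $\fm_D$ generated by $T_xD$ is the sum of the non-compact simple ideals of $\Lie H_D(\RR)$, and $\fm_D\cap\mathfrak t_x=T_xD$. The group $H_D$ is the smallest $\QQ$-subgroup whose real Lie algebra contains $\fm_D$.
\end{itemize}

In particular, if $x\in D\cap D'$ and $T_xD\subset T_xD'$, then $D\subset D'$ and $H_D\subset H_{D'}$.

For $D$ weakly special and $so\in D$, we define $\cO(D,s)$ as in Paragraph \ref{intro-frames}, and we put
$$
\fk(D,s)=\Ad(s^{-1})\Lie H_D(\CC).
$$
Translation by $s$ identifies $\mathfrak g/\fp$ with $T_{so}\HH_g$. Under this identification,
\begin{equation}\label{eq-tangent}
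T_{so}D=(\fk(D,s)+\fp)/\fp .
\end{equation}

\subsection{The period torsor}\label{torsor}

Fix a weakly special subdomain $D$, and put $H=H_D$. Let $\Gamma'$ be as in (W1), and contained in the principal congruence subgroup of level $3$. The smooth variety $S'=\Gamma'\backslash D$ carries a principally polarized abelian scheme. Set
$$
\Omega=\Gamma'\backslash(D\times H(\CC)).
$$
We regard $[x,k]\in\Omega$ as the basis of de Rham cohomology at $x$ whose coordinates in the marking are the columns of $k$. Then $\Omega$ is a closed algebraic subvariety of the bundle of all bases over $S'$ (\cite{BT}, Lemma 2.7).

The position of the Hodge filtration with respect to such a basis defines a morphism
$$
\varrho:\Omega\to\check D,\qquad[x,k]\mapsto k^{-1}x .
$$
It is $H$-equivariant, hence smooth and surjective. Its fiber over $x_0$ is $\Gamma'\backslash\{k\in H(\CC)\mid kx_0\in D\}$. The set in braces fibers over $D$, with fiber a parabolic subgroup, so it is connected. Thus the fibers of $\varrho$ are irreducible of dimension $\dim H$. Finally, change of basis defines a morphism
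$$
\mu:\{(p,s)\in\Omega\times G\mid\varrho(p)=so\}\to B_g,\qquad([x,k],s)\mapsto u(ks).
$$

For fixed $s$ with $so\in\check D$, the map $\mu(\,\cdot\,,s):\varrho^{-1}(so)\to B_g$ is finite. Indeed, it is a closed immersion into the pullback of $B_g$ to $S'$, followed by a finite morphism. If $so\in D$, its image is $u(\cO(D,s))$. This set is therefore closed and irreducible of dimension $\dim H$, and
\begin{equation}\label{eq-orbit}
u(\cO(D,s))=\Lambda(u(s),\fk(D,s)).
\end{equation}

We need the Ax--Schanuel theorem in the following form.

\begin{theorem}[\cite{BT}, Theorem 1.3; cf. \cite{BCFN}, Theorem A]\label{thm-AS}
Let $Y_0\subset D$ be a connected locally closed complex submanifold which lies in no smaller weakly special subdomain. Then the Zariski closure of $\{[x,1]\mid x\in Y_0\}$ in $\Omega$ has dimension at least $\dim Y_0+\dim H$.
\end{theorem}

\subsection{The Ax--Lindemann property}

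By a \emph{patch} we mean a connected real analytic submanifold of some $\RR^m$ which is contained in a real algebraic set of the same dimension.

\begin{prop}\label{prop-AL}
Let $U$ be a patch, and let $F:U\to\BB$ be the restriction of a polynomial map. Let $D$ be the smallest weakly special subdomain containing $F(U)o$. If a closed subvariety $V\subset B_g$ contains $u(F(U))$, then it contains $u(\cO(D,s))$ for every $s\in F(U)$.
\end{prop}

\begin{proof}
Let $\mathcal U\subset\CC^m$, $W\subset G$ and $Y\subset\check D$ be the complex Zariski closures of $U$, $F(U)$ and $F(U)o$. They are irreducible, and $\dim_\CC\mathcal U=\dim_\RR U$. Near a point of $U$ which is smooth on $\mathcal U$, the patch $U$ is a maximal totally real submanifold of $\mathcal U$. By the identity principle, $F$ maps a neighborhood of this point in $\mathcal U$ into $u^{-1}(V)$.

The maps $\mathcal U\to W\to Y$ are dominant. We therefore obtain a non-empty connected open subset $W_0$ of the smooth locus of $W$ such that $W_0\subset u^{-1}(V)$, and such that $Y_0=W_0o$ is open in the smooth locus of $Y$. By (W1), $Y_0\subset D$. If $Y_0$ lies in a weakly special subdomain $D'$, then $Y\subset\check D'$, so that $F(U)o\subset D'$ and $D\subset D'$.

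The variety $\varrho^{-1}(Y)$ is irreducible of dimension $\dim Y+\dim H$. By Theorem \ref{thm-AS}, the points $[x,1]$ with $x\in Y_0$ are Zariski dense in it.

Now consider $\mathcal Q=\{(p,s)\in\Omega\times W\mid\varrho(p)=so\}$. It is smooth over $W$ with irreducible fibers, hence irreducible of dimension $\dim W+\dim H$. Let $Z\subset\mathcal Q$ be the Zariski closure of $\{([so,1],s)\mid s\in W_0\}$. It is irreducible and dominates $\varrho^{-1}(Y)$. Its fibers over the dense set of points $[x,1]$, $x\in Y_0$, have dimension at least $\dim W-\dim Y$. Hence $\dim Z\ge\dim W+\dim H$, and $Z=\mathcal Q$.

Since $\mu([so,1],s)=u(s)\in V$ for $s\in W_0$, we get $\mu(\mathcal Q)\subset V$. Finally, if $s\in F(U)$ and $ks\in\cO(D,s)$, then $([kso,k],s)\in\mathcal Q$, and its image under $\mu$ is $u(ks)$.
\end{proof}

\section{Admissible subdomains}

In this section we fix a closed subvariety $V\subset B_g\times\mathbf A^n$. We show that the maximal orbits contained in its fibers lie over finitely many families of subdomains.

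\subsection{Definition and first properties}

\begin{defi}
Let $u(s)\in V_w$. A weakly special subdomain $D$ is \emph{admissible} for $(s,w)$ if $so\in D$ and $u(\cO(D,s))\subset V_w$. It is \emph{maximal} for $(s,w)$ if it is maximal under inclusion among the admissible ones.
\end{defi}

The point $\{so\}$ is admissible, so that maximal subdomains exist.

\begin{obs}\label{rem-move}
If $D$ is maximal for $(s,w)$, then it is maximal for $(s_1,w)$ whenever $s_1\in\cO(D,s)$. Indeed, for every weakly special $D'\supset D$ we have $H_{D'}\supset H_D$, and so $\cO(D',s_1)=\cO(D',s)$.
\end{obs}

\begin{lemma}\label{lemma-hull}
Let $F:U\to\BB$ be a polynomial map on a patch, and let $\fk\subset\mathfrak g$ be a semisimple subalgebra. Suppose that $\Lambda(u(s),\fk)\subset V_w$ for all $s\in F(U)$. Then there is a weakly special subdomain $D$ which, for every $s\in F(U)$, is admissible for $(s,w)$ and contains the germ $s\exp(\fk)o$. In particular, $\fk\subset\fk(D,s)+\fp$.
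\end{lemma}

\begin{proof}
Being semisimple, $\fk$ is the Lie algebra of a connected algebraic subgroup $K\subset G(\CC)$. Let $U'$ be the connected component of $\{(z,k)\in U\times K\mid F(z)k\in\BB\}$ containing $U\times\{1\}$. It is a patch. The map $(z,k)\mapsto u(F(z)k)$ takes values in $V_w$ near $U\times\{1\}$, hence on all of $U'$. We conclude by Proposition \ref{prop-AL} and (\ref{eq-tangent}).
\end{proof}

\subsection{Finiteness}

\begin{prop}\label{prop-finite}
As $(s,w)$ varies and $D$ runs over the maximal subdomains for $(s,w)$, the groups $H_D$ fall into finitely many $\Gamma$-conjugacy classes.
\end{prop}

\begin{proof}
After translating by $\Gamma$, we may assume that $s\in\BB_\cF$. Put $x=so$. Let $\mathcal M(s,w)$ be the set of semisimple subalgebras $\fm\subset\Lie G(\RR)$ which are generated by $\fm\cap\mathfrak t_x$ and satisfy
$$
\Lambda(u(s),\Ad(s^{-1})\fm_\CC)\subset V_w .
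$$
If $D$ is admissible, then $\fm_D\in\mathcal M(s,w)$ by (W3) and (\ref{eq-orbit}). Conversely, let $\fm\in\mathcal M(s,w)$. Lemma \ref{lemma-hull}, with $U$ a point, gives an admissible $D$ with $\fm\cap\mathfrak t_x\subset T_xD$, so that $\fm\subset\fm_D$. It follows that the maximal elements of $\mathcal M(s,w)$ are exactly the $\fm_D$ with $D$ maximal for $(s,w)$.

By Lemmas \ref{lemma-def} and \ref{lemma-leaf}, the set of subalgebras which are maximal in $\mathcal M(s,w)$ for some $(s,w)\in\BB_\cF\times\CC^n$ is definable. It is countable, because $\fm_D$ is determined by the $\QQ$-group $H_D$. A countable definable set is finite, and $\fm_D$ determines $H_D$ by (W3).
\end{proof}

\begin{coro}\label{coro-families}
There are finitely many special subdomains with a decomposition $X=X_1\times X_2$ as in Paragraph \ref{ws}, such that every maximal subdomain is a $\Gamma$-translate of some $X_1\times\{y\}$.
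\end{coro}

\begin{proof}
By Proposition \ref{prop-finite}, it suffices to treat the subdomains $D$ with $H_D$ equal to a given group $H$. The identity component $\mathcal N$ of the normalizer of $H$ in $\GSp_{2g}$ is reductive. The points of $\HH_g$ whose Mumford--Tate group lies in $\mathcal N$ form finitely many $\mathcal N(\RR)^+$-orbits, each of which is a special subdomain (\cite{moonen}, Section 2). If $H_D=H$, then $D$ lies in one of these orbits $X$. Let $\mathbf M\subset\mathcal N$ be the generic Mumford--Tate group of $X$. Then $H\subset H_X=\mathbf M^{\rm der}$, and $H$ is normal in $\mathbf M$. It thus defines a decomposition $X=X_1\times X_2$, for which $D=X_1\times\{y\}$.
\end{proof}

\part{The arithmetic of CM frames}

\section{Conjugates of CM frames}

In this section we compute the action of $\Aut(\CC)$ on points of $B_g$ lying over CM points. We then choose conjugates which are described by algebraic data of small height.

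\subsection{Complexity of CM points}

For a CM point $x\in\HH_g$, let $R_x$ be the center of the endomorphism ring of the corresponding abelian variety, and put $\Delta(x)=|\disc R_x|$. The point $x$ is algebraic, of degree bounded in terms of $g$.

\begin{theorem}\label{thm-cm}
There are $\kappa_0,\delta>0$ such that, for every CM point $x\in\cF$,
\begin{enumerate}
\item the height of $x$ is $\ll\Delta(x)^{\kappa_0}$ (\cite{PT}, Theorem 3.1);
\item the $\Gal(\Qb/\QQ)$-orbit of $j_g(x)$ has $\gg\Delta(x)^{\delta}$ elements (\cite{tsimerman}, Section 5).
\end{enumerate}
All constants depend only on $g$.
\end{theorem}

\subsection{Reciprocity for period matrices}\label{recip}

Let $A$ be a CM abelian variety over $\Qb$, with Mumford--Tate torus $T$. Let $f$ be a basis of $H^1_{\rm dR}(A/\Qb)$, with period matrix $P$. Let $Z$ be the center of $\End(A)\otimes\QQ$, and let $E\subset\CC$ be a Galois number field which splits $Z$.

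The reflex norm attaches to a finite idele $a$ of $E$ an element $r(a)\in T(\mathbf A_f)$. It acts on the adelic Tate module of $A$ through an element of $Z\otimes\mathbf A_f$, whose eigenvalues are products of the conjugates of $a$ over subsets of $\Gal(E/\QQ)$.

Let $\sigma\in\Aut(\CC/E)$, and let $a$ correspond to $\sigma$ under the suitably normalized Artin map. By the main theorem of complex multiplication (\cite{milne05}, Theorem 11.2), there is a unique quasi-isogeny $\alpha:A\to\sigma A$ such that
\begin{equation}\label{eq-cm}
\alpha(r(a)v)=\sigma v
\end{equation}
for every $v$ in the adelic Tate module. Define a matrix $M$ over $\Qb$ by $\alpha^*(\sigma f)=fM$, and set
$$
t=PM\sigma(P)^{-1}.
$$
Note that $\alpha$ and $M$ depend only on $a$ and on the restriction of $\sigma$ to $\Qb$. For a product of abelian varieties, $\alpha$, $M$ and $t$ are block diagonal.

\begin{lemma}\label{lemma-recip}
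\begin{enumerate}
\item We have $t\in T(\CC)$.
\item Suppose that $A$, with its marking, corresponds to the point $so$ for some $s\in\BB$, and that $\sigma$ fixes $s$ and $2\pi i$. Choose a marking of $\sigma A$, and let $h^{-1}\in\GL_{2g}(\QQ)$ be the matrix of $\alpha^*$. Then $hts\in\BB$ and $\sigma(u(s))=u(hts)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The torus $T$ is the stabilizer of the Hodge classes in the spaces $H^1(A,\QQ)^{\otimes m}\otimes H_1(A,\QQ)^{\otimes m}$. Let $\xi$ be such a class, written in Betti coordinates. By Deligne's theorem (\cite{deligne}, Theorem 2.11), there is a Hodge class $\sigma\xi$ on $\sigma A$ whose de Rham and étale components are the conjugates of those of $\xi$.

Since $r(a)$ fixes $\xi$, equation (\ref{eq-cm}) shows that $\alpha^*(\sigma\xi)$ and $\xi$ have the same étale component. Hence they are equal. On the other hand, $\xi$ has coordinates $P^{-1}\xi$ in the basis $f$, so $\sigma\xi$ has coordinates $\sigma(P)^{-1}\xi$ in the basis $\sigma f$. Therefore $\alpha^*(\sigma\xi)$ has Betti coordinates $t\xi$, and $t\xi=\xi$.

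(2) The basis attached to $u(s)$ is $e=fP^{-1}s$. The basis attached to $\sigma(u(s))$ is $\sigma e=(\sigma f)\sigma(P)^{-1}s$. Thus $\alpha^*(\sigma e)$ has Betti coordinates $ts$, and $\sigma e$ has Betti coordinates $hts$.
\end{proof}

\subsection{Periods over a finitely generated field}

A finitely generated field may contain CM periods. The next lemma says that a single abelian variety accounts for all of them.

\begin{lemma}\label{lemma-A0}
Every finitely generated subfield of $\CC$ is contained in a finitely generated field $L\ni2\pi i$ for which there is a CM abelian variety $A_0\ne0$ with the following properties.
\begin{enumerate}
\item The variety $A_0$ and a basis $f_0$ of its de Rham cohomology are defined over $L\cap\Qb$, and the period matrix $P_0$ of $f_0$ has entries in $L$.
\item For every CM abelian variety $A$ over $\Qb$, with period matrix $P$,
$$
\trdeg_LL(P)=\dim\MT(A\times A_0)-\dim\MT(A_0).
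$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L_1$ be the given field with $2\pi i$ adjoined, and write $\mathcal P(A)=\Qb(P)$. Choose a CM abelian variety $A_0\neq0$ which minimizes the integer
$$
\epsilon(A)=\trdeg\big(L_1\mathcal P(A)/\mathcal P(A)\big).
$$
Let $L$ be generated by $L_1$, by a number field of definition of $(A_0,f_0)$, and by $P_0$. For $A'=A\times A_0$ we have $\epsilon(A')\le\epsilon(A_0)$, hence equality. Computing the transcendence degree of $L_1\mathcal P(A')$ over $\mathcal P(A_0)$ in two ways, we get
$$
\trdeg\big(L_1\mathcal P(A')/L_1\mathcal P(A_0)\big)=\trdeg\big(\mathcal P(A')/\mathcal P(A_0)\big).
$$
The left-hand side is $\trdeg_LL(P)$. The right-hand side is given by Theorem \ref{thm-gpc}.
\end{proof}

\begin{obs}
If one considers only CM points in a fixed isogeny class, one may take $A_0$ in this class. Both sides of (2) then vanish, and Theorem \ref{thm-gpc} is not needed.
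\end{obs}

\subsection{Conjugates of small height}

Fix $L$ and $A_0$ as in Lemma \ref{lemma-A0}, and put $g_0=\dim A_0$. For a CM point $x\in\HH_g$, let $E_x$ be the smallest Galois number field which splits both $R_x\otimes\QQ$ and the center of $\End(A_0)\otimes\QQ$. Its degree is bounded, and $|\disc E_x|$ is bounded by a polynomial in $\Delta(x)$. In this paragraph, all bounds depend only on $g$ and $A_0$.

\begin{prop}\label{prop-conj}
There are constants $d_1$ and $\kappa$ with the following property. Let $s\in\BB_\cF$ be algebraic over $L$, and suppose that $x=so$ is a CM point. Then there is $Q\in\GL_{2g}(\CC)$ such that every $\sigma_0\in\Gal(\overline L/L(s)E_x)$ extends to some $\sigma\in\Aut(\CC)$ satisfying
$$
\sigma(u(s))=u(s'),\qquad s'=h\,Q\diag(z)Q^{-1}s\in\BB_\cF .
$$
Here $h\in\GL_{2g}(\QQ)$, the vector $z\in\Qb^{2g}$ has degree at most $d_1$, and both have height $\ll\Delta(x)^\kappa$.
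\end{prop}

\begin{proof}
Let $A$ be the marked abelian variety corresponding to $x$, and put
$$
A'=A\times A_0,\qquad T'=\MT(A'),\qquad T_0=\MT(A_0),\qquad P'=\diag(P,P_0).
$$
Let $K$ be the identity component of the kernel of the surjection $p:T'\to T_0$. Choose $Q$ and $Q_0$ over $\Qb$ such that $\diag(Q,Q_0)$ diagonalizes $T'$.

\emph{Step 1: the matrix $h$.} Let $a$ be a finite idele of $E_x$ corresponding to $\sigma_0$. We may multiply $a$ by an element of $E_x^\times$. By Minkowski's bound, we may thus assume that $a$ is integral and generates an ideal of norm $N\le|\disc E_x|^{1/2}$.

Let $\sigma_1$ be any extension of $\sigma_0$ to $\CC$. Paragraph \ref{recip}, applied to $A'$, gives a quasi-isogeny $\alpha\times\alpha_0$, a matrix $M'$, and an element $t'=(t,t_0)\in T'(\CC)$. Mark $\sigma_1A$ so that its period point $x'$ lies in $\cF$, and let $h^{-1}$ be the matrix of $\alpha^*$.

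By the description of their eigenvalues, $r(a)$ and $Nr(a)^{-1}$ are integral. Let $m$ be the product of $N$ with the index of $R_x$ in its maximal order; this index is at most $\Delta(x)^{1/2}$. Then $m\,r(a)^{\pm1}$ preserves the integral Tate module of $A$. By (\ref{eq-cm}), both $mh$ and $mh^{-1}$ have integer entries.

Since $hts\in\BB$, we have $h\in\GSp_{2g}(\QQ)$ and $hx=x'$. The multiplier $\nu$ of $h$ is positive, and $\nu^g=\det h\le m^{2g}$. For $\tau=X+iY\in\HH_g$, put
$$
g_\tau=\begin{pmatrix}Y^{1/2}&XY^{-1/2}\\0&Y^{-1/2}\end{pmatrix}.
$$
Then $\nu^{-1/2}g_{x'}^{-1}hg_x$ lies in the stabilizer of $i\mathbf 1_g$ in $G(\RR)$, which is compact. On $\cF$ the matrices $X$ and $Y^{-1}$ are bounded. As $\Delta(x')=\Delta(x)$, Theorem \ref{thm-cm} (1) bounds the entries of $g_{x'}$ and $g_x^{-1}$ by a polynomial in $\Delta(x)$. The same then holds for the height of $h$.

\emph{Step 2: the element $t_0$.} The automorphism $\sigma_1$ fixes $A_0$, $f_0$ and $P_0$. Hence $\alpha_0$ is a quasi-isogeny of $A_0$ to itself, and $t_0$ is the matrix of $\alpha_0^*$. In particular, $t_0\in T_0(\QQ)$. As in Step 1, $m_0t_0^{\pm1}$ has integer entries for some positive integer $m_0\ll N$.

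An element of $T_0(\RR)$ is a similitude of the positive definite form attached to a polarization. So all eigenvalues of $t_0$ have absolute value $|\det t_0|^{1/2g_0}\le m_0$. They therefore have degree at most $2g_0$ and height at most $m_0^2$.

\emph{Step 3: a small point in the coset $t'K$.} The torus $T'_\CC$ is generated by the Galois conjugates of the Hodge cocharacter, whose weights are $0$ and $1$. In the chosen diagonal coordinates, there are thus only finitely many possibilities for $T'\subset\mathbf G_m^{2g+2g_0}$. For each of them, fix an integer $\ell\ge1$, a homomorphism $\psi:T_0\to T'$ such that $p\circ\psi$ is the $\ell$-th power map, and a finite set $\Theta$ of torsion points of $\ker p$ meeting all of its components.

Choose $t_1\in T_0(\Qb)$ with $t_1^\ell=t_0$. The set $\psi(t_1)\Theta$ meets every component of $p^{-1}(t_0)$, so it contains a point $\theta\in t'K(\CC)$. Up to roots of unity of bounded order, the diagonal coordinates of $\theta$ are monomials with bounded exponents in $\ell$-th roots of the eigenvalues of $t_0$. By Step 2, the first block of $\theta$ is $Q\diag(z)Q^{-1}$, with $z$ as in the statement.

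\emph{Step 4: the choice of $\sigma$.} Let $\rho\in\Aut(\CC/\overline L)$. Lemma \ref{lemma-recip} (1), with the trivial idele, gives $\rho(P')\in T'(\CC)P'$. As $\rho$ fixes $P_0$, we even have $\rho(P')\in(\ker p)P'$. The locus of $P'$ over $\overline L$ is irreducible, so it is contained in $KP'$. By Lemma \ref{lemma-A0} (2), it has dimension $\dim K$. It is therefore equal to $KP'$.

Since $K$ is defined over $\QQ$, the locus of $\sigma_1(P')=t'^{-1}P'M'$ is $Kt'^{-1}P'M'$. Since $\theta$ and $M'$ are algebraic, the locus of $\theta^{-1}P'M'$ is $K\theta^{-1}P'M'$. These two loci coincide, so there is $\rho\in\Aut(\CC/\overline L)$ with
$$
\rho\sigma_1(P')=\theta^{-1}P'M'.
$$
Put $\sigma=\rho\sigma_1$. It extends $\sigma_0$, and so has the same $\alpha$, $M'$ and $h$ as $\sigma_1$, while $P'M'\sigma(P')^{-1}=\theta$. We conclude by Lemma \ref{lemma-recip} (2), noting that $s'o=hx=x'\in\cF$.
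\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}

We now compare an upper and a lower bound for the number of conjugates of the image of a maximal subdomain.

\subsection{Counting by patches}

\begin{lemma}\label{lemma-count}
Let $(Z_y)$ be a definable family of subsets of $\RR^m$, let $k\ge1$ and $\varepsilon>0$. For every $y$ and every $R\ge1$, the points of $Z_y$ of degree at most $k$ and height at most $R$ are covered by $\ll R^\varepsilon$ patches contained in $Z_y$. The implied constant does not depend on $y$ or $R$.
\end{lemma}

\begin{proof}
By the counting theorem of Pila and Wilkie, in the form of \cite{pila11}, Theorem 3.6, these points are covered by $\ll R^{\varepsilon/2}$ subsets $W\subset Z_y$. The sets $W$ are taken from a fixed definable family, and each of them is contained in a semialgebraic set of the same dimension.

We argue by induction on $r=\max_y\dim Z_y$. By analytic cell decomposition in $\RR_{\rm an,exp}$ \cite{DM}, each $W$ is a union of boundedly many connected analytic cells, again taken from a fixed definable family. The cells of dimension $r$ are patches. To the family of cells of smaller dimension we apply the induction hypothesis, with $\varepsilon/2$ in place of $\varepsilon$.
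\end{proof}

\subsection{Preliminary reductions}

Let $V$, $L$ and $d$ be as in Theorem \ref{thm-main}. Consider one of the finitely many products $X=X_1\times X_2$ of Corollary \ref{coro-families}. Suitable arithmetic quotients $S_i$ of $X_i$ give a finite morphism
$$
\phi:S_1\times S_2\to A_g
$$
induced by $j_g$. Fix the first component $x_1\in X_1$ of some CM point of $X$, and let $\bar x_1$ be its image in $S_1$. Enlarging $L$ preserves the hypotheses on $(s,w)$. We may thus assume that $V$ and all the data $S_i$, $\phi$, $\bar x_1$ are defined over $L$, and that $L$ is as in Lemma \ref{lemma-A0}. From now on, all bounds are independent of $(s,w)$.

Let $(s,w)$ satisfy the hypotheses of the theorem, and let $D$ be maximal for $(s,w)$. By (W2), $D$ is special. We shall prove that $j_g(D)$ belongs to a finite set.

After translating by $\Gamma$, we have $D=X_1\times\{y\}$. A point of $X$ is CM if and only if both of its components are special, so $x=(x_1,y)$ is a CM point of $D$. The variety $\{k\in H_D\mid kso=x\}$ is non-empty. It is defined by equations of bounded degree over a number field of bounded degree, so it has an algebraic point $k$ of bounded degree. By Remark \ref{rem-move}, we may replace $s$ by $ks$.

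Translating once more by $\Gamma$, and writing $\bar y$ for the image of $y$ in $S_2$, we reach the following situation:
\begin{itemize}
\item $x=so$ is a CM point of $\cF$, and $D$ is maximal for $(s,w)$;
\item $j_g(x)=\phi(\bar x_1,\bar y)$ and $j_g(D)=\phi(S_1\times\{\bar y\})$;
\item the field $L'=L(s,w)E_x$ has bounded degree over $L$.
\end{itemize}
Since $\phi$ is finite, $\bar y$ is defined over $\overline L$. Let $n(D)$ be the number of conjugates of the subvariety $j_g(D)$ under $\Gal(\overline L/L')$.

\subsection{The lower bound}

\begin{lemma}\label{lemma-lower}
We have $n(D)\gg\Delta(x)^\delta$.
\end{lemma}

\begin{proof}
The image of $\Gal(\overline L/L')$ in $\Gal(\Qb/\QQ)$ has index at most $[L':L]\,[L\cap\Qb:\QQ]$. By Theorem \ref{thm-cm} (2), the point $j_g(x)$ has $\gg\Delta(x)^\delta$ conjugates over $L'$, and hence so does $\bar y$.

For a given subvariety $Y\subset A_g$, the number of points $\bar y'$ with $\phi(S_1\times\{\bar y'\})=Y$ is bounded. Indeed, the fiber of $\phi$ over any point of $Y$ meets all the corresponding sets $S_1\times\{\bar y'\}$.
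\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{lemma-upper}
For every $\varepsilon>0$, we have $n(D)\ll_\varepsilon\Delta(x)^\varepsilon$.
\end{lemma}

\begin{proof}
Put $\fk=\fk(D,s)$. This subalgebra is defined over $L'$, because $H_D$ is defined over $\QQ$. Let $Q$ be given by Proposition \ref{prop-conj}. For a real matrix $h$ and $z\in\CC^{2g}=\RR^{4g}$, put $F(h,z)=hQ\diag(z)Q^{-1}s$, and set
$$
Z=\{(h,z)\mid F(h,z)\in\BB_\cF,\ \Lambda(u(F(h,z)),\fk)\subset V_w\}.
$$
By Lemmas \ref{lemma-def} and \ref{lemma-leaf}, $Z$ is a member of a fixed definable family, with parameters $Q$, $s$, $w$ and $\fk$.

Let $\sigma_0\in\Gal(\overline L/L')$, and let $\sigma$, $h$, $z$ and $s'=F(h,z)$ be as in Proposition \ref{prop-conj}. The automorphism $\sigma$ fixes $V_w$, $\fk$ and $2\pi i$. By (\ref{eq-orbit}) and Lemma \ref{lemma-leaf},
\begin{equation}\label{eq-conj}
\Lambda(u(s'),\fk)=\sigma\big(u(\cO(D,s))\big)\subset V_w .
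\end{equation}
Thus $(h,z)\in Z$. By Lemma \ref{lemma-count}, the points $(h,z)$ obtained in this way lie in $\ll_\varepsilon\Delta(x)^\varepsilon$ patches $U\subset Z$. For each such $U$, let $D_U$ be the subdomain given by Lemma \ref{lemma-hull}. It suffices to prove that
\begin{equation}\label{eq-claim}
\sigma(j_g(D))=j_g(D_U)\qquad\text{whenever }(h,z)\in U .
\end{equation}

The germ $s'\exp(\fk)o$ lies in $D_U$, and $j_g(D_U)$ is closed. Projecting (\ref{eq-conj}) to $A_g$, we get $\sigma(j_g(D))\subset j_g(D_U)$. Both varieties are irreducible, so it remains to show that $\dim D_U\le\dim D$.

Put $\fk_1=\sigma^{-1}\fk(D_U,s')$. This is a semisimple subalgebra of $\mathfrak g$. Apply $\sigma^{-1}$ to the conclusions of Lemma \ref{lemma-hull} at $s'$. Since $\fk$ and $\fp$ are fixed by $\sigma$, we obtain
$$
\Lambda(u(s),\fk_1)\subset V_w,\qquad\fk\subset\fk_1+\fp,\qquad\dim(\fk_1+\fp)/\fp=\dim D_U .
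$$
We now apply Lemma \ref{lemma-hull} to $\fk_1$ and to the single point $s$. It gives a subdomain $D'$, admissible for $(s,w)$, with $\fk_1\subset\fk(D',s)+\fp$. By (\ref{eq-tangent}), we have $T_xD\subset T_xD'$ and $\dim D'\ge\dim D_U$. The first relation gives $D\subset D'$, and so $D=D'$ by maximality. This proves (\ref{eq-claim}).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm-main}]
Lemma \ref{lemma-lower} and Lemma \ref{lemma-upper}, with $\varepsilon=\delta/2$, show that $\Delta(x)$ is bounded. By Theorem \ref{thm-cm} (1) and Northcott's theorem, $x$ belongs to a finite set. As $\phi$ is finite, so does $\bar y$, and therefore so does $j_g(D)=\phi(S_1\times\{\bar y\})$.
\end{proof}

\section{Applications}

In this section we deduce the remaining statements of the introduction, and we give two examples which explain the form of Theorem \ref{thm-main}.

\subsection{Derivatives of modular functions}\label{proof-der}

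\begin{proof}[Proof of Theorem \ref{thm-der}]
Since $S$ is of abelian type, we may identify $D$ with a special subdomain of some $\HH_g$, in such a way that $H=H_D$ has the same adjoint group as the group defining $S$. Passing to a finite cover of $S$ only enlarges $\mathcal K$. So we may assume that $S=\Gamma'\backslash D$, as in Paragraph \ref{torsor}.

Choose $s_0\in G(\CC)$ with $s_0o=o'$, and put
$$
B_D=\varrho^{-1}(o')=\Gamma'\backslash\{k\in H(\CC)\mid ko'\in D\}.
$$
This is a smooth irreducible variety of dimension $\dim H$, and $\iota:[k]\mapsto u(ks_0)$ is a finite morphism to $B_g$ with injective differential. The left invariant vector field on $B_D$ attached to $\xi\in\Lie H(\CC)$ is sent by $\iota$ to $v_{\Ad(s_0^{-1})\xi}$. It is therefore algebraic.

Define $\varphi:D\to B_D$ by $\varphi(\exp(z)o')=[\exp z]$. This map lifts the uniformization of $S$. As $N^+$ is commutative, $\varphi$ sends the vector fields $\partial/\partial z_i$ to left invariant ones. It follows that there are a Zariski open subset $B^\circ\subset B_D$ meeting $\varphi(D)$ and a regular function $\Psi$ on $B^\circ$, such that $\Phi=\Psi\circ\varphi$ on $\varphi^{-1}(B^\circ)$. The function $\Psi$ is not constant.

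Let $V'\subset B_D\times\mathbf A^1$ be the union of the graph of $\Psi$ and of $(B_D\setminus B^\circ)\times\mathbf A^1$. It is closed, and so is $V=(\iota\times{\rm id})(V')$. We have $\dim V_w<\dim H$ for every $w$. Enlarge $L$ so that $N^+$ and $s_0$ are defined over $L$.

Let $x=\exp(z)o'$ be a CM point as in the statement. Then $s=\exp(z)s_0$ has entries in $L(x)$, which has bounded degree over $L$. Put $w=\Phi(x)$ if $\varphi(x)\in B^\circ$, and $w=0$ otherwise. In both cases $u(s)\in V_w$. Theorem \ref{thm-main} gives a special subdomain $D'\ni x$, with $j_g(D')$ in a fixed finite set, such that
$$
\dim H_{D'}\le\dim V_w<\dim H .
$$
Hence no $\Gamma$-translate of $D'$ contains $D$. The inverse image of $j_g(D')$ in $S$ is thus a finite union of proper special subvarieties, and it contains the image of $x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro-pila}]
Choose a non-constant polynomial $F$ vanishing on $V$. The functions $j$, $j'$, $j''$ are algebraically independent over $\CC$ \cite{mahler}, and hence so are the $3n$ components of $J$. Thus $\Phi=F\circ J$ is not constant, and we apply Theorem \ref{thm-der} to its zeros.
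\end{proof}

\subsection{The Hodge decomposition at CM points}\label{proof-split}

\begin{proof}[Proof of Theorem \ref{thm-split}]
Let $o^-$ be the span of the first $g$ basis vectors of $\CC^{2g}$. Sending a frame to the span of $\eta_1,\dots,\eta_g$ defines a morphism $q:B_g\to C_g$. In terms of a marking, $q(u(s))$ is the class of the pair $(so,so^-)$, and $c(j_g(x))$ is the class of $(x,\bar x)$.

Let $Z$ be the Zariski closure of $c(\mathcal S)$. For each $x\in j_g^{-1}(\mathcal S)$, linear algebra gives $s\in G(\QQ(x,\bar x))$ with $so=x$ and $so^-=\bar x$. Apply Theorem \ref{thm-main} to $V=q^{-1}(Z)$. We obtain a special subdomain $D\ni x$, with $j_g(D)$ in a fixed finite set, such that $q(u(ks))\in Z$ for every $k\in H_D(\RR)^+$. Since $k$ is real, $q(u(ks))=c(j_g(kx))$. Hence $c(j_g(D))\subset Z$. Finitely many such sets cover $c(\mathcal S)$, and their Zariski closures are irreducible because $D$ is a connected real analytic manifold.
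\end{proof}

\subsection{Two examples}

\begin{ex}\label{ex-degree}
The degree bound in Theorem \ref{thm-main} is necessary. Let $\Delta_{12}$ be the modular discriminant, viewed as a function on $B_1$, and let $V$ be the surface where it takes the value $\Delta_{12}(i)$. For every $\tau\in\QQ(i)\cap\HH$, the quotient $\Delta_{12}(\tau)/\Delta_{12}(i)$ is a non-zero algebraic number. Rescaling the frame, we find $s\in\SL_2(\Qb)$ with $so=\tau$ and $u(s)\in V$. These points lie over infinitely many CM points of $A_1$, while $V$ contains no orbit of positive dimension.
\end{ex}

\begin{ex}
The maximal special subvarieties of $J^{-1}(V)$ need not form finitely many $\SL_2(\ZZ)^n$-orbits. Take $n=2$ and the equations
$$
j(\tau_2)=j(\tau_1),\qquad j'(\tau_2)=-j'(\tau_1).
$$
They hold on no special curve. However, for every odd $c\ge1$, they hold at
$$
\tau_1=\frac{i-1}{c},\qquad\tau_2=\frac{\tau_1}{c\tau_1+1},
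$$
which is a CM point of discriminant $-4c^2$. Theorem \ref{thm-main} accounts for these points. The corresponding frames lie on orbits of diagonal copies of $\SL_2(\CC)$ along which both equations hold, and all these orbits lie over the diagonal of $Y(1)^2$.
\end{ex}

\end{document}
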